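# The Regularity of Ideals Generated in a Fixed Degree

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $r(n,d)$ be the largest Castelnuovo–Mumford regularity of an ideal generated by forms of degree at most $d$ in $n$ variables over a field $K$. This function is known to be doubly exponential in $n$. We determine the base of the upper exponential when $K$ has positive characteristic: for every $d\ge 2$ we have $r(n,d)=d^{\varphi^{\,n+o(n)}}$, where $\varphi$ is the golden ratio. In particular, the worst regularity of an ideal of quadrics is $2^{\varphi^{\,n+o(n)}}$, and this growth already occurs in the first syzygies. In characteristic zero we show that the base lies between $3^{1/3}$ and $\varphi$.

## 1 Introduction

Let $S=K[x_1,\dots,x_n]$, and let $r(n,d)$ be the maximum of $\operatorname{reg} I$ over the ideals $I\subset S$ generated by forms of degree $\le d$. We write $F_0=0,\ F_1=1,\ F_2=1,\dots$ for the Fibonacci numbers, and $\varphi=(1+\sqrt5)/2$.

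The classical upper bound is $r(n,d)\le (2d)^{2^{n-2}}$. It is due to Galligo [1979] and Giusti [1984] in characteristic zero, and to Caviglia and Sbarra [2005] in general. The refinements of Chardin, Fall and Nagel [2008] and of Caviglia and De Stefani [2021] keep an exponent of order $2^n$. For first syzygies, bounds of this shape go back to Hermann [1926], and Lazard [1992] indicates how to replace the base $2$ by $\sqrt3$.

Double exponentials cannot be avoided, by the examples of Mayr and Meyer [1982] as adapted by Bayer and Stillman [1988]. Each squaring of the degree costs these examples many variables. Yap [1991] reduced the cost to about two when $d$ is large, which gives the base $\sqrt2$. For quadrics, Koh [1998] obtained a syzygy of degree $2^{2^{k-1}}$ in $22k-1$ variables, which gives the base $2^{1/22}$. These results leave open the true rate of growth; see Bayer and Mumford [1993] for a discussion of the gap. We settle the problem in positive characteristic, for each degree $d$.

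**Theorem 1.1** *If $K$ has characteristic $p>0$, there is a constant $c$, depending only on $p$, such that for all $n,d\ge2$*
$$d^{\,\varphi^{\,n-cn^{4/5}}}\ \le\ r(n,d)\ \le\ d^{\,(2n+5)F_n}.$$
*For large $n$ the lower bound also holds for the largest degree of a minimal first syzygy.*

Since $\log F_n\sim n\log\varphi$, the case of quadrics reads as follows.

**Corollary 1.2** *In positive characteristic, $\displaystyle\lim_{n\to\infty}\tfrac1n\log\log r(n,2)=\log\varphi$.*

We begin in Section 2 with the upper bound, which holds over every field.

**Theorem 1.3** *If $n\ge 2$ and $I\subset S$ is generated by $\mu$ forms of degree $\le d$, then $\operatorname{reg}I\le(9\mu d)^{F_n}$.*

In Section 3 we use the Frobenius map to build a linear system with coefficients of low degree whose solutions involve $x_n^{D}$, where $D\ge d^{F_n}$. Each step of the construction uses one variable and takes the exponents $D_{k-1},D_k$ to $D_{k+1}=D_kD_{k-1}$.

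This system has $n^{O(n)}$ equations, while there are only $O(n^2)$ independent quadrics. Nor can we spend even one more variable at each step without lowering the base. In Section 4 we show that any system with a short enough description can be encoded in an ideal generated in degree $d$, using only $O(n^{4/5})$ new variables.

Our lower bound depends on the characteristic, and we do not determine the base in characteristic zero. In Section 5 we prove what we can there.

**Theorem 1.4** *Over every field, $r(n,d)\ge d^{\,3^{\,n/3-O(n^{4/5})}}$, uniformly in $d\ge2$.*

## 2 Eliminating a variable

Regularity is unchanged by field extension, so in this section we assume that $K$ is infinite. We follow Hermann's method of replacing a matrix by a larger matrix in one variable fewer. The gain comes from the fact that Cramer's rule produces all the syzygies away from codimension 2. One use of the rule then controls two eliminations. Lazard [1992] also treats two variables together.

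Let $A:F\to F'$ be a homogeneous map of graded free $S$-modules whose entries have degree $\le d$, and let $Z=\ker A$. Suppose that $F$ has a basis $e_i$ of at most $N$ elements, with $0\le\deg e_i<\beta$. Set $\delta=Nd$.

We say that a graded torsion-free module $Z$ is *spanned in degree $b$* if $Z_b$ contains $\operatorname{rank}Z$ independent elements. It is then spanned in all larger degrees. A free module spanned in degree $b$ has a basis in degrees $\le b$.

**Lemma 2.1** *There are an ideal $\Delta$, generated by forms of degree $\le\delta$ with no common factor, and a submodule $Z^0\subset Z$, generated in degrees $\le\beta+\delta$, with the following property. Let $R$ be an $S$-algebra that is a domain. If a nonzero multiple of $w\in F\otimes R$ lies in the image of $Z\otimes R$, then $\Delta w$ lies in the image of $Z^0\otimes R$. In particular, $Z$ is spanned in degree $\beta+\delta$.*

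*Proof.* Let $r=\operatorname{rank}A$, and keep only $r$ independent rows of $A$. This does not change $Z$. For a set $B$ of $r$ columns, let $\Delta_B$ be the corresponding minor divided by the greatest common divisor of all these minors. For a set $C$ of $r+1$ columns, Cramer's rule gives an element $z_C=\sum_{i\in C}\pm\Delta_{C\setminus i}\,e_i$ of $Z$. Let $\Delta$ and $Z^0$ be generated by the $\Delta_B$ and the $z_C$ respectively.

If $\Delta_B\neq0$ and $z=\sum z_ie_i\in Z$, then with suitable signs
$$\Delta_B\,z=\sum_{i\notin B}\pm z_i\,z_{B\cup i},$$
because both sides lie in $Z$ and have the same coordinates outside $B$. This identity is linear in $z$, and $F\otimes R$ is torsion-free, so it also holds for $w$. ∎

Let $S'=K[x_2,\dots,x_n]$. The elements $x_1^ae_i$ form an $S'$-basis of $F$, and we give $x_1^ae_i$ the *weight* $a+\deg e_i$. The weight of an element of $F$ is the largest weight occurring in it. Write $F_{<b}$ for the $S'$-module of elements of weight $<b$.

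**Lemma 2.2** *Suppose that $n\ge2$ and that $Z$ is spanned in degree $b\ge\beta$. Make a general linear change of variables, and set $Z'=Z\cap F_{<b}$.*

*(a) $Z'$ is the kernel of a homogeneous matrix over $S'$ with entries of degree $\le d$. Its source has rank $\le Nb$ and has a basis in degrees from $0$ to $b-1$.*

*(b) $\operatorname{reg}_SZ\le\max\{b,\ \operatorname{reg}_{S'}Z'\}$.*

*(c) $Z'$ is spanned in degree $b+3\delta$.*

*Proof.* The map $A$ does not raise weights, so $Z'$ is the kernel of $F_{<b}\to F'_{<b}$. The entries of this map are coefficients of powers of $x_1$ in the entries of $A$. This proves (a).

Let $G$ be the free module generated by independent elements $g_1,\dots,g_\rho\in Z_b$, where $\rho=\operatorname{rank}Z$. The point $P=(1:0:\dots:0)$ is general. We may therefore assume that the $g_i(P)$ form a basis of $\ker A(P)$, and that $P\notin V(\Delta)$.

If $z\in Z$ has weight $t\ge b$, its part of weight $t$ lies in $\ker A(P)\otimes S'$. So we can lower the weight of $z$ by subtracting an $S'$-combination of the $x_1^{t-b}g_i$. Also, the independence of the $g_i(P)$ shows that every nonzero element of $G$ has weight $\ge b$. Thus $Z=G\oplus Z'$ as $S'$-modules. In particular $Z/G\cong Z'$ is finite over $S'$, and so has the same local cohomology over $S$ as over $S'$. This proves (b).

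For (c), choose a general point $Q\in K^{n-1}$. Then the space $Z'(Q)$ of values at $Q$ has dimension $\operatorname{rank}Z'$. Since $V(\Delta)$ has codimension $\geq 2$, the line through $P$ and $(0:Q)$ misses it. After a change of $x_2,\dots,x_n$ we may assume that $Q=(1,0,\dots,0)$. The line then has coordinate ring $R=K[x_1,x_2]$, and $\Delta R\supset(x_1,x_2)^{2\delta}$.

Let $H$ be the image of $Z$ in $F\otimes R$, and let $H^*$ be the set of elements having a nonzero multiple in $H$. Since $(F\otimes R)/H^*$ is torsion-free, $H^*$ is free. By Lemma 2.1, $H^*$ is spanned in degree $\beta+\delta$ and $\Delta H^*\subset H$. Hence $H^*_t=H_t$ for $t=b+3\delta$.

Now let $z\in Z'$ be homogeneous. Its image in $F\otimes R$ has weight $<b$. Multiplying or dividing it by a power of $x_2$, we get an element $w\in H^*_t$ of weight $<b$. Lift $w$ to $Z_t$, and write the lift as $g+z'$ with $g\in G$ and $z'\in Z'_t$. The image of $g$ in $F\otimes R$ has weight $<b$, so it is zero, again by the independence of the $g_i(P)$. Thus $z'(Q)=z(Q)$. It follows that $Z'_t(Q)=Z'(Q)$, which proves (c). ∎

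*Proof of Theorem 1.3.* Let $Z_0$ be the module of syzygies of the given generators. Set
$$N_0=\mu,\qquad b_1=d+1+N_0d,\qquad N_j=N_{j-1}b_j,\qquad b_{j+1}=b_j+3N_{j-1}d .$$
By Lemma 2.1, $Z_0$ is spanned in degree $b_1$. Applying Lemma 2.2 repeatedly, we obtain modules $Z_j$ in $n-j$ variables. Each $Z_j$ is the kernel of a map with source of rank $\le N_j$, it is spanned in degree $b_{j+1}$, and
$$\operatorname{reg}Z_{j-1}\le\max\{b_j,\ \operatorname{reg}Z_j\}.$$
The module $Z_{n-1}$ is free, so $\operatorname{reg}Z_{n-1}\le b_n$. Therefore $\operatorname{reg}Z_0\le b_n$ and $\operatorname{reg}I\le b_n$.

Put $U_j=9N_jd$. Since $N_j\ge2N_{j-1}$ and $b_1\le3N_0d$, we have
$$b_{j+1}=b_1+3d(N_0+\dots+N_{j-1})\le U_{j-1}.$$
Thus $U_1\le U_0^2$ and $U_{j+1}\le U_jU_{j-1}$, so $U_j\le U_0^{F_{j+2}}$. Finally $b_n\le U_{n-2}\le U_0^{F_n}$. ∎

## 3 Linear systems for high powers

By a *system* with coefficients in a set $\Theta$ we mean a finite list of equations, each of one of the forms
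$$c=c'+c'',\qquad c=\theta c'\quad(\theta\in\Theta),\qquad c=0,$$
with distinct unknowns in each equation. A homogeneous linear equation whose coefficients are products of elements of $\Theta$ can be put in this form by adding unknowns.

We call a family of systems, indexed by $n$, *succinct* if:

- its equations and unknowns are named by bit strings of length $O(n\log n)$;
- an equation can be computed from its name and from $n$ in space $O(n\log n)$.

The implied constants may depend on $p$, but not on $d$.

In this section $K$ has characteristic $p>0$ and $n\ge3$. Let $e$ be the largest power of $p$ that is $\le d-1$. Set
$$m=n+1,\qquad \alpha=12(m+1),$$
and let $q$ be $e$ times the smallest power of $p$ that is $\ge4(m+1)$. Then $q\ge d$ and $q/e=O(n)$.

**Theorem 3.1** *Let $D=q^{F_n}$. There is a succinct system over $S$, with coefficients among $1,x_i,x_i^e$, in which the values taken by one of the unknowns form an ideal $\mathfrak J$ with*
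$$x_n^D\in\mathfrak J\subset(x_1,\dots,x_{n-1},x_n^D).\tag{1}$$

As in Mayr and Meyer [1982], the equations for one power call many times on those for smaller powers. Here, however, the variable used at each step is not set to zero. It becomes a function on a new ring, and the equations compute the right answer only modulo an ideal of that ring.

Set $D_i=q^{F_{i+1}}$ for $i\ge-1$. Thus $D_{-1}=1$, $D_0=D_1=q$, and $D_{i+1}=D_iD_{i-1}$. For $1\le k\le n-1$ put
$$P_k=K[x_k,\dots,x_n],\qquad \mathfrak a_k=\big(x_k^{3D_{k-1}},\ x_{k+1}^{3\alpha D_k}\big),$$
$$\Theta_k=\{1\}\cup\{x_j^{D_i}\mid k\le j\le n,\ -1\le i\le k\}.$$

We define $S$-algebras $B_k$, free over $P_k$, starting from $B_1=S$. Given $B_k$ with $k\le n-2$, let $u$ be a new indeterminate and set
$$y=x_{k+1}^{\alpha D_{k-2}},\qquad s=x_{k+2}^{\alpha^2D_k},\qquad f=u^m+\sum_{j=k+1}^nx_j^{D_k}u^{m-j}s^j .$$
The ring $C=P_{k+1}[u]/(uf-y)$ is free of rank $m+1$ over $P_{k+1}$. We make it a $P_k$-algebra by $x_k\mapsto sf$, and define
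$$B_{k+1}=B_k\otimes_{P_k}C=B_k[u]/(uf-y,\ x_k-sf).$$
This ring is free over $C$, and hence over $P_{k+1}$.

Let $W=D_{k-1}$, a power of $p$. Put
$$U=u^W,\qquad V=s^W,\qquad X=x_k^W,\qquad Y=y^W=x_{k+1}^{\alpha D_k}.$$
Raising the defining equations to the power $W$, we find that in $B_{k+1}$
$$X=VG,\qquad Y=UG,\qquad G=\sum_{j=0}^m\theta_jU^{m-j}V^j.\tag{2}$$
Here $\theta_0=1$, $\theta_j=x_j^{D_{k+1}}$ for $k+1\le j\le n$, and the other $\theta_j$ are $0$. This is our only use of the characteristic.

**Lemma 3.2** *Let $\mathfrak n=(U,V)B_{k+1}$. Then $\operatorname{gr}_{\mathfrak n}B_{k+1}$ is the polynomial ring $(B_{k+1}/\mathfrak n)[U,V]$. Moreover,*
$$\mathfrak a_kB_{k+1}\subset\mathfrak n^{3m+3}\qquad\text{and}\qquad\mathfrak n\subset\mathfrak a_{k+1}B_{k+1}.$$

*Proof.* The ideal $(uf-y,U,V)\subset P_{k+1}[u]$ has radical $(x_{k+1},x_{k+2},u)$. So $(U,V)$ is a complete intersection ideal of the Cohen–Macaulay ring $C$. The first assertion follows, since $B_{k+1}$ is flat over $C$.

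We have $\mathfrak a_k=(X^3,Y^3)$, and $X,Y\in\mathfrak n^{m+1}$ by (2). This gives the first inclusion.

For the second, let $z=W/(m+1)\ge4$ and $t=\lceil z/4\rceil$, so that $2t-1\le\lfloor z\rfloor$. Since $u^{m+1}\in(y,s)$, we have
$$U\in(y,s)^{\lfloor z\rfloor}\subset(y^t,s^t).$$
Also $V\in(s^t)$. Finally $\alpha t\ge3W$, so $y^t$ is a multiple of $x_{k+1}^{3D_k}$ and $s^t$ is a multiple of $x_{k+2}^{3\alpha D_{k+1}}$. ∎

The next lemma recovers each coefficient of $G$ from $X$ and $Y$ alone.

**Lemma 3.3** *Let $k+1\le i\le n$. There is a list of $O(m^2)$ homogeneous linear equations, with coefficients $1,X,Y$, in unknowns $c,c'$ and $O(m^2)$ others, such that:*

*(a) For each $c\in B_{k+1}$ the equations have a solution in $B_{k+1}$ with $c'=\theta_ic$.*

*(b) If elements of $B_{k+1}$ satisfy the equations modulo $\mathfrak a_kB_{k+1}$, then $c'\equiv\theta_ic$ modulo $\mathfrak a_{k+1}B_{k+1}$.*

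*Proof.* Call a sequence $\gamma=(\gamma_0,\dots,\gamma_{m+1})$ a *chain* if $X\gamma_l=Y\gamma_{l+1}$ for $0\le l\le m$. Our equations say that $\gamma^0,\dots,\gamma^m$ and $\eta^0,\dots,\eta^m$ are chains, and that
$$Yc=\sum_{j=0}^m\gamma^j_j,\qquad Yc'=\sum_{j=0}^m\eta^j_j,\qquad \gamma^i=\eta^0.\tag{3}$$

For $h\in B_{k+1}$, the sequence $[h]=(U^{m+1-l}V^lh)_l$ is a chain, by (2). Taking $\gamma^j=[\theta_jc]$ and $\eta^j=[\theta_j\theta_ic]$ proves (a).

For (b), Lemma 3.2 shows that the equations hold modulo $\mathfrak n^{3m+3}$. Thus each of our chains $\gamma$ satisfies $G(V\gamma_l-U\gamma_{l+1})\in\mathfrak n^{3m+3}$. The initial form of $G$ has degree $m$ and is monic in $U$, so it is a nonzerodivisor. Hence
$$V\gamma_l-U\gamma_{l+1}\in\mathfrak n^{m+3}.$$

Suppose that all the $\gamma_l$ lie in $\mathfrak n^t$, with $t\le m+1$. Their forms $\bar\gamma_l$ of degree $t$ then satisfy $V\bar\gamma_l=U\bar\gamma_{l+1}$ in the polynomial ring $\operatorname{gr}_{\mathfrak n}B_{k+1}$. This forces $\bar\gamma_l=U^{m+1-l}V^l\bar h$ for a form $\bar h$ of degree $t-m-1$. So the $\bar\gamma_l$ vanish if $t\le m$. It follows that
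$$\gamma\equiv[h(\gamma)]\pmod{\mathfrak n^{m+2}}$$
for an element $h(\gamma)$ that is unique modulo $\mathfrak n$.

Now compare forms of degree $m+1$ in (3). Modulo $\mathfrak n$, the three equations give
$$h(\gamma^i)\equiv\theta_ic,\qquad h(\eta^0)\equiv c',\qquad h(\gamma^i)\equiv h(\eta^0).$$
Since $\mathfrak n\subset\mathfrak a_{k+1}B_{k+1}$, this proves (b). ∎

*Proof of Theorem 3.1.* Given a system $\Sigma$ with coefficients in $\Theta_{k+1}$, we form a system $\Sigma^\flat$ with coefficients in $\Theta_k$, in two steps.

First, replace each equation $c'=x_i^{D_{k+1}}c$ by a copy of the equations of Lemma 3.3, with new auxiliary unknowns.

Second, represent each unknown by a polynomial in $u$ of degree $\le m$, whose $m+1$ coefficients are unknowns in $B_k$. Such a polynomial $h$ is zero in $B_{k+1}$ if and only if
$$h=(uf-y)h_1+(x_k-sf)h_2$$
for some $h_1,h_2\in B_k[u]$ of degree $\le m$. Replace each equation $h=0$ by this identity, with new unknowns $h_1,h_2$, and compare coefficients of $u$. All the coefficients that occur are products of $n^{O(1)}$ elements of $\Theta_k$.

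By Lemma 3.3 and the inclusion $\mathfrak a_kB_{k+1}\subset\mathfrak a_{k+1}B_{k+1}$, this construction has two properties.

- A solution of $\Sigma$ in $B_{k+1}$, with any choice of representatives, extends to a solution of $\Sigma^\flat$ in $B_k$.
- A solution of $\Sigma^\flat$ in $B_k/\mathfrak a_kB_k$ gives a solution of $\Sigma$ in $B_{k+1}/\mathfrak a_{k+1}B_{k+1}$.

Start with the single equation $c=x_n^Dc'$, whose coefficient lies in $\Theta_{n-1}$, and apply $\flat$ a total of $n-2$ times. Then replace each multiplication by $x_j^q$ with $q/e$ multiplications by $x_j^e$. The unknown $c$ is now represented by its coefficients with respect to the monomials in the various $u$'s. Let $c_0$ be the coefficient of $1$, and add equations setting the other coefficients to zero. Let $\mathfrak J\subset S$ be the ideal of values of $c_0$.

The first property gives $x_n^D\in\mathfrak J$. The second shows that $\mathfrak J$ maps into $(x_n^D)B_{n-1}+\mathfrak a_{n-1}B_{n-1}$. Since each $f$ is divisible by its $u$, there is a homomorphism $B_{n-1}\to K[x_n]$ that fixes $x_n$ and kills $x_1,\dots,x_{n-1}$ and all the $u$'s. It takes $\mathfrak a_{n-1}$ into $(x_n^D)$. This proves (1).

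It remains to check that the system is succinct. At each step an equation is replaced by $n^{O(1)}$ equations, in a pattern that depends only on $n$, $k$ and the type of the equation. Name each new equation or unknown by appending an index of $O(\log n)$ bits to the name of the equation or unknown that gave rise to it. The final names have length $O(n\log n)$. To compute an equation, read its name from left to right, remembering only the current equation and the names of its at most three unknowns. This takes space $O(n\log n)$. ∎

## 4 Encoding a system in few variables

In this section $K$ is any field.

**Theorem 4.1** *Let $1\le e\le d-1$. Suppose that a succinct system over $S$, with coefficients among $1,x_i,x_i^e$, defines an ideal $\mathfrak J$ satisfying (1) for some $D\ge1$. Then there is an ideal generated by forms of degree $d$, in $n+O(n^{4/5})$ variables, that has a minimal first syzygy of degree $\ge D+d$.*

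We simulate a machine by binomials and store numbers in complementary pairs of exponents, as Mayr and Meyer do. To save variables, we keep only one block of the tape in binary form at a time.

*Proof.* We first turn the system into a module, then describe the module by a machine, and finally write down the ideal.

**The module.** Let $A$ be the matrix of the system. Its entries lie in $\Gamma=\{0,\pm1,\pm x_i,\pm x_i^e\}$. Let $M$ be the cokernel of the columns other than that of $c_0$, and let $\epsilon\in M$ be the class of the column of $c_0$. Then $\mathfrak J=\operatorname{ann}\epsilon$.

Adjoin $\epsilon$, and the successive partial sums of each column, as new generators. This gives a presentation of $M$ in which every relation is a sum of three terms, each an element of $\Gamma$ times a generator. The terms can be computed from the name of the relation in space $O(n\log n)$.

**The machine.** We use a deterministic machine with a fixed finite set of states and a tape of $\lambda=O(n\log n)$ cells. Each cell has a writable bit and a read-only symbol; the read-only symbols mark the fields and supply $n$. In each working state the machine does one of two things:

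- it *writes*, changing the scanned bit and the state according to that bit;
- it *moves*, changing the position of the head and the state according to that position.

There are three initial states $\sigma_1,\sigma_2,\sigma_3$ and a halting state $\sigma_h$. Fix a surjection $\gamma$ from the set of positions to $\Gamma$. Started in state $\sigma_v$ at the first cell, with any tape content, the machine computes the $v$-th term of the relation named in its input field. It halts with the name of the generator on an otherwise zero tape, and with the head at a position $\theta$ such that $\gamma(\theta)$ is the coefficient. If the input names no relation, the coefficient is $0$.

We regard every tape content $r$ as naming a generator $\epsilon_r$, adding free summands to $M$ for unused names. We take $\epsilon_0=\epsilon$.

Add one further state $\sigma_\infty$, and give each configuration a *value* in $M$ as follows. A configuration with state $\sigma_\infty$ and tape $r$ has value $\epsilon_r$. A configuration from which the machine halts at position $\theta$ with tape $r$ has value $\gamma(\theta)\epsilon_r$. All others have value $0$.

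**The letters.** Let $L=\lceil n^{2/5}\rceil$ and $\Lambda=2^L-1$. Pad the tape and divide it into $\ell=O(n^{3/5}\log n)$ blocks of length $L$. Each block holds an integer between $0$ and $\Lambda$. We introduce the following new variables, which we call *letters*:

- one letter for each state;
- $f_j,a_j,b_j$ for each block $1\le j\le \ell$;
- $h_i$, and two pairs $(\rho_{i,0},\rho_{i,1})$ and $(\tau_{i,0},\tau_{i,1})$, for each place $0\le i<L$.

Consider a monomial in the letters that contains, counting multiplicities, exactly one state, one $f_j$, one $h_i$, and one letter from each pair. Its $\rho$'s and $\tau$'s are the binary digits of two integers $R$ and $T$. Call the monomial *admissible* if its exponents satisfy
$$\deg a_j+\deg b_j+T=\Lambda,\qquad \deg a_j+R\le\Lambda,$$
and $\deg a_l+\deg b_l=\Lambda$ for all $l\ne j$.

An admissible monomial represents the following configuration. The head is at place $i$ of block $j$. Block $j$ holds $\deg a_j+R$, and each other block $l$ holds $\deg a_l$. Note that no proper multiple of an admissible monomial is admissible.

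Write
$$Z=\prod_i\rho_{i,0}\tau_{i,0},\qquad O=\prod_i\tau_{i,1},$$
$$\rho_i^-=\rho_{0,1}\cdots\rho_{i-1,1}\,\rho_{i,0},\qquad \rho_i^+=\rho_{0,0}\cdots\rho_{i-1,0}\,\rho_{i,1},$$
and define $\tau_i^\pm$ in the same way. Replacing $\rho_i^-$ by $\rho_i^+$ adds $1$ to $R$.

**The ideal.** Let $J\subset S[\text{letters}]$ be generated by the following elements.

(i) $(f_ja_j)(\rho_i^-\tau_{i'}^-)-f_j(\rho_i^+\tau_{i'}^+)$ and $(f_jb_j)\tau_i^--f_j\tau_i^+$, for all $i,i',j$.

(ii) $(\sigma h_i\rho_{i,\beta}O)-(\sigma'h_i\rho_{i,\beta'}O)$, for all $i$ and each writing instruction $(\sigma,\beta)\to(\sigma',\beta')$.

(iii) $f_j(\sigma h_iZ)-f_{j'}(\sigma'h_{i'}Z)$, for each move $(\sigma,j,i)\to(\sigma',j',i')$.

(iv) $f_j(\sigma_hh_iZ)-\gamma(j,i)(\sigma_\infty f_1h_0Z)$, for all $i,j$.

(v) $\sum_{v=1}^3(\sigma_vf_1h_0Z)$.

Let $\pi:S[\text{letters}]\to M$ be the $S$-linear map that sends an admissible monomial to the value of its configuration, and sends all other monomials in the letters to $0$. We claim that $\pi(J)=0$.

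Multiply one of the generators by a monomial in the letters. The monomials in the letters that result are either all admissible or all inadmissible. Indeed, (i) preserves $\deg a_j+R$ and $\deg a_j+\deg b_j+T$. In (ii) we have $T=\Lambda$, so admissibility forces $\deg a_j=\deg b_j=0$, and block $j$ holds $R$. In (iii)–(v) we have $R=T=0$, so the conditions are the same for all blocks.

Suppose that the monomials are admissible. In (i) they represent the same configuration. In (ii) and (iii) they represent consecutive configurations. The element (iv) is killed by the definition of value, and (v) maps to a relation of $M$. This proves the claim.

Conversely, each configuration is represented by a unique admissible monomial with $R=T=0$. By (i), this monomial is congruent modulo $J$ to the one with $T=\Lambda$. So every step of the machine is a congruence modulo $J$.

Let $g_r$ be the monomial with $R=T=0$ that represents the state $\sigma_\infty$, the first cell and the tape $r$. By (iv) and (v), the $g_r$ satisfy the relations of $M$ modulo $J$. Thus $\epsilon_r\mapsto g_r$ defines a map $M\to S[\text{letters}]/J$.

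Set $g=g_0=\sigma_\infty f_1h_0Z(b_1\cdots b_\ell)^\Lambda$. The map just constructed shows that $x_n^Dg\in J$. If $wg\in J$, then applying $\pi$ shows that the constant term of $w$ with respect to the letters lies in $\mathfrak J$. Hence, by (1),
$$x_n^D\in J:g\subset(x_n^D,\ \text{all the other variables}).\tag{4}$$

**Lowering the degrees.** The monomial $g$, the $\tau_i^\pm$, and the monomials in parentheses in (i)–(v) can all be computed from the letters by $O(L^2+\ell)=O(n^{4/5})$ multiplications. For this we use successive partial products, and repeated squaring for the exponent $\Lambda$.

For each multiplication, adjoin a new variable and the quadric that defines it. This changes neither the quotient ring nor (4). Now $g$ is a variable, and all the generators of $J$ have degree $\le\max\{2,e+1\}\le d$.

Homogenize $g$ and the generators of $J$ to forms of degree $d$, using one more variable. Let $I$ be the ideal that these forms generate. Any homogeneous generating set of their syzygies dehomogenizes to a generating set of the syzygies of the original polynomials. The coefficients of $g$ in these syzygies generate $J:g$. By (4), one of the coefficients has degree $\ge D$. So $I$ has a minimal first syzygy of degree $\ge D+d$. ∎

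*Proof of Theorem 1.1.* An ideal generated in degrees $\le d$ needs at most $(d+1)^n\le d^{2n}$ generators. The upper bound therefore follows from Theorem 1.3.

Theorems 3.1 and 4.1 give an ideal in $n+O(n^{4/5})$ variables with a minimal first syzygy of degree at least $q^{F_n}+d$. Its regularity is at least
$$q^{F_n}\ge d^{\varphi^{n-2}}.$$
Adjoining variables changes neither the regularity nor the degrees of the syzygies, so the lower bound holds for every large number of variables. Enlarging $c$ takes care of the remaining cases. ∎

## 5 Arbitrary fields

Without the Frobenius map we can still cube the exponent at the cost of three variables. The binomial $x-z^Ey$ below plays the same part as the binomial generator in the example of Caviglia [2004].

*Proof of Theorem 1.4.* Take $e=d-1$ and $E_k=(2e)^{3^k}$. Consider systems over $S$ with coefficients among $1$, $x_j$ and $x_j^{E_k}$ for $j>3k$. Set $\mathfrak b_k=(x_1,\dots,x_{3k})$.

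Write $E=E_k$ and $(x,y,w)=(x_{3k+1},x_{3k+2},x_{3k+3})$. For a later variable $z$, replace the equation $c'=z^{E^3}c$ by
$$y^Ew^Ec-y^{2E}c'=(x-z^Ey)h+(wy^E-x^Ey)h',$$
with new unknowns $h,h'$.

The two binomials on the right generate an ideal containing $y^E(w-z^{E^2}y)$. It therefore contains $y^E(w^E-z^{E^3}y^E)$. So the new equation is solvable whenever $c'=z^{E^3}c$.

Conversely, suppose that the new equation holds modulo $\mathfrak b_k$. Substitute $x=z^Ey$ and $w=z^{E^2}y$, cancel $y^{2E}$, and set $y=0$. We get $c'\equiv z^{E^3}c$ modulo $\mathfrak b_{k+1}$.

Now let $k=\lfloor(n-1)/3\rfloor$. Start from the equation $c_0=x_n^{E_k}c'$ and descend to $k=0$, as in the proof of Theorem 3.1. We obtain a succinct system satisfying (1) with $D=E_k\ge d^{3^k}$. Theorem 4.1 completes the proof. ∎

Thus in characteristic zero the base lies between $3^{1/3}=1.44\ldots$ and $\varphi=1.61\ldots$. The proof of Lemma 3.3 needs $f^W$ to be a polynomial in $u^W$ and $s^W$, and we know of no substitute for this. We do not know whether the rate of growth of $r(n,d)$ depends on the characteristic.
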